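# The Bessel$_\beta$ line ensemble: construction, rate of convergence and uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wu constructed the Bessel line ensemble as the hard-edge limit of non-intersecting squared Bessel processes of index $a\ge0$. This is the case $\beta=2$ of the $\beta$-Laguerre process. We prove functional convergence for every $\beta>0$ and $a>-1$, and determine the rate, which is $1/N$ up to a power of $\log N$. For $\beta\ge1$ the limit has a Gibbs property. We also solve the limiting infinite system of SDEs from every configuration whose interaction series has a summable tail. Its stationary solutions are exactly the scale mixtures of the new ensemble.

## 1. Introduction

Fix $\beta>0$ and $a>-1$, and put $\delta=\beta(a+1)$. With independent Brownian motions $B_i$, consider

$$dY_i=2\sqrt{Y_i}\,dB_i+\Big(\delta+2\beta\sum_{j\ne i}\frac{Y_i}{Y_i-Y_j}\Big)dt,\qquad 0\le Y_1\le Y_2\le\cdots.\tag{1}$$

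Let $Y^N$ be the $N$-particle solution started from $0$. Its hard-edge scaling is

$$L^N(t)=Y^N(N/\beta+t).$$

As we check in Section 3, $L^N(t)$ has the law of $(1+\beta t/N)\xi^N$, where $\xi^N$ has density proportional to

$$\Delta(y)^\beta\prod_{i=1}^Ny_i^{\delta/2-1}e^{-\beta y_i/(2N)},\qquad \Delta(y)=\prod_{i<j}(y_j-y_i),\quad 0<y_1<\dots<y_N.\tag{2}$$

For $\beta=2$, $Y^N$ is the non-intersecting squared Bessel process of index $a$ [KO], and Wu's ensemble $\mathcal L^{N,a}$ has the law of $8L^N(\cdot/8)$.

### Previous results

* For $\beta=2$ and $a\ge0$, Wu [W] proved functional convergence of $L^N$, without a rate, and the squared Bessel Gibbs property of the limit.
* For $\beta=2$ and $a>-1$, Katori and Tanemura [KT] constructed determinantal dynamics from certain infinite configurations. They proved relaxation to equilibrium from the squared Bessel zeros.
* For $\beta=2$ and $a\ge1$, the infinite SDE was solved for almost every equilibrium configuration by Honda and Osada [HO]. Uniqueness under side conditions is due to Osada and Tanemura [OT].
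* For general $\beta$, Ramírez and Rider [RR] treated a single time. For all $\beta>0$, $a>-1$ and $k$, the vector $(\xi^N_1,\dots,\xi^N_k)$ converges in law to $(\xi_1,\dots,\xi_k)$, where $0<\xi_1<\xi_2<\cdots$ is the spectrum of the stochastic Bessel operator. We use this theorem. See [K] for recent fixed-time operator approximations.

General-$\beta$ dynamics have been constructed at the soft edge [L, GXZ, HZ] and, for $\beta\ge1$, in the bulk [T, AL]. A different dynamics preserving the $\beta=2$ Bessel point process is studied in [AM]. To my knowledge, the hard-edge line ensemble had not been constructed for general $\beta$. Even for $\beta=2$, I know of no process-level rate and no classification of the stationary solutions of (1).

### Results

Let $\mathbb X$ be the set of nondecreasing sequences $y$ in $[0,\infty]$ with $\sum_i(1+y_i)^{-1}<\infty$. This is exactly the condition for the series in (1) to have a summable tail. Finite configurations are padded with $\infty$. For $\lambda\ge1$ put

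$$r_\lambda(x)=\frac1{\lambda+x},\qquad G_\lambda(y)=\sum_i r_\lambda(y_i),\qquad d_\lambda(y,y')=\sum_i|r_\lambda(y_i)-r_\lambda(y'_i)|.$$

We omit the subscript when $\lambda=1$. The space $(\mathbb X,d)$ is complete and separable, and

$$d_\lambda\le d\le\lambda^2d_\lambda,\qquad d(\theta y,y)\le2|\theta-1|\,G(y)\quad(\theta\ge\tfrac12).\tag{3}$$

A *solution* is an adapted, $d$-continuous, $\mathbb X$-valued process with the following properties. Coordinates that start at $\infty$ stay there. The others stay finite, are distinct for almost every $t$, and satisfy (1), with $\sum_{j\ne i}Y_i/|Y_i-Y_j|$ locally integrable in time. If $Y$ is a solution and $\sigma>0$, so is $\sigma Y(\cdot/\sigma)$.

**Theorem 1.** For every $\beta>0$ and $a>-1$ there is a stationary solution $(\mathcal B(t))_{t\in\mathbb R}$ whose one-time law is that of $\xi$, with the following properties.

(i) For every $T>0$ there are $c,C>0$ such that, for all large $N$,

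$$\frac cN\le\inf_{\text{couplings}}\mathbb E\Big[1\wedge\sup_{|t|\le T}d\big(L^N(t),\mathcal B(t)\big)\Big]\le\frac{C(\log N)^{11/2}}N .$$

In particular, $L^N$ converges weakly to $\mathcal B$ as a line ensemble.

(ii) Let $\beta\ge1$. Then the curves of $\mathcal B$ never meet. Let $I\subset\mathbb N$ be a finite interval, let $u<v$, and condition on $\mathcal B$ outside $I\times(u,v)$. The conditional law of the remaining curves is that of independent squared Bessel bridges of dimension $\delta$ with the given endpoints, reweighted by

$$W=\mathbf 1\{\text{strict ordering on }[u,v]\}\,\exp\Big(-\frac{\beta(\beta-2)}2\int_u^v\sum_{\substack{i<j\\ \{i,j\}\cap I\ne\emptyset}}\frac{y_i+y_j}{(y_i-y_j)^2}\,dt\Big).$$

For $\beta=2$ the exponential equals $1$. Thus Theorem 1 contains the main theorem of [W] and extends it to $-1<a<0$, where the bridges reflect at $0$. We claim no Gibbs property for $\beta<1$, and we do not claim that the power of $\log N$ is sharp.

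**Theorem 2.** For all $\beta>0$ and $a>-1$, equation (1) has a pathwise unique strong solution from every initial condition in $\mathbb X$. Solutions driven by the same Brownian motions preserve the coordinatewise order. They depend continuously on the initial condition, in probability and locally uniformly in time.

**Theorem 3.** Let $\beta>0$ and $a>-1$.

(i) If $y_k/k^2\to\sigma\pi^2/4$ with $0<\sigma<\infty$, then the solution from $y$ satisfies $Y(t+\cdot)\Rightarrow\sigma\mathcal B(\cdot/\sigma)$ in $C([0,\infty),\mathbb X)$ as $t\to\infty$.

(ii) The stationary solutions of (1) are exactly the mixtures of the processes $\sigma\mathcal B(\cdot/\sigma)$, $\sigma\in(0,\infty]$. Here $\sigma=\infty$ denotes the empty configuration.

Part (ii) assumes no moment bounds and no asymptotic density.

### Methods and credit

The dynamical estimates come from an $L^1$ comparison in the style of Yamada–Watanabe and Kruzhkov, related to Bourgade's observable [B]. The removal of collision terms follows an idea of Cépa and Lépingle [CL]. At a fixed time we combine three tools: the loop-equation moment method of [BMP], a change of variables as in [S, BFG], and the Holley–Preston inequality. Theorem 3(ii) uses an approximate Hopf–Lax formula.

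Constants may depend on $\beta$, $a$ and $T$. Standard stochastic calculus is used as in [RY].

## 2. A comparison inequality

For a smooth nondecreasing $\varphi$ on $[0,\infty)$ define

$$v(y)=y\varphi'(y),\qquad s(y)=\delta\varphi'(y)+2y\varphi''(y),\qquad V(y,z)=\frac{v(y)-v(z)}{y-z},$$

$$\Psi(y)=\sum_is(y_i)+2\beta\sum_{i<j}V(y_i,y_j).$$

The sums run over finite coordinates. Below, $M$ denotes a continuous local martingale.

**Lemma 4.** Let $Y,Y'$ be solutions driven by the same Brownian motions. Then

$$d\sum_i\big(\varphi(Y_i)-\varphi(Y_i')\big)^+\le dM+\big[\Psi(Y\vee Y')-\Psi(Y')\big]dt$$

in each of these cases:

(a) $Y$ and $Y'$ have the same finite number of particles;

(b) $\varphi'$ has compact support;

(c) $\varphi=-r_\lambda$.

In cases (b) and (c), equality holds if $Y$ is empty.

*Proof.* We have $d\langle Y_i-Y_i'\rangle\le4|Y_i-Y'_i|\,dt$, so $Y_i-Y_i'$ has no local time at $0$ [RY, Lemma IX.3.3]. With $e_i=\mathbf 1\{Y_i>Y_i'\}$, the formulas of Tanaka and Itô give

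$$d\big(\varphi(Y_i)-\varphi(Y'_i)\big)^+=e_i\,d\big(\varphi(Y_i)-\varphi(Y_i')\big).$$

The drift of $\varphi(Y_i)$ is $s(Y_i)+2\beta\sum_{j\ne i}v(Y_i)/(Y_i-Y_j)$. In cases (a) and (b) only finitely many $i$ contribute on a bounded time interval. We may therefore sum over $i$ and group the interaction into pairs.

Fix $i<j$, and write $y<z$ and $y'<z'$ for the corresponding coordinates of $Y$ and $Y'$. It suffices to show that

$$e_i\Big[\frac{v(y)}{y-z}-\frac{v(y')}{y'-z'}\Big]+e_j\Big[\frac{v(z)}{z-y}-\frac{v(z')}{z'-y'}\Big]\le V(y\vee y',z\vee z')-V(y',z').$$

If $e_i=e_j$, this is an equality. For $(e_i,e_j)=(1,0)$, the right side minus the left side is

$$v(y)\Big[\frac1{z-y}-\frac1{z'-y}\Big]+v(z')\Big[\frac1{z'-y}-\frac1{z'-y'}\Big]\ge0.$$

For $(e_i,e_j)=(0,1)$ it is

$$v(z)\Big[\frac1{z-y'}-\frac1{z-y}\Big]+v(y')\Big[\frac1{z'-y'}-\frac1{z-y'}\Big]\ge0.$$

Infinite coordinates in case (b) are covered by taking limits.

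For (c), take a smooth cutoff $0\le\chi\le1$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Apply (b) with $\varphi_R'(y)=r_\lambda(y)^2\chi(y/R)$ and $\varphi_R(\infty)=0$. Uniformly in $R\ge\lambda$ we have $|s_R|+|v_R'|\le Cr_\lambda^2$, and hence $|V_R(y,z)|\le Cr_\lambda(y)r_\lambda(z)$. Since $G_\lambda$ is locally bounded along solutions, dominated convergence applies to all ordinary and stochastic integrals as $R\to\infty$. ∎

In case (c), with $r_i=r_\lambda(y_i)$,

$$-\Psi=\sum_i\big((4-\delta)r_i^2-4\lambda r_i^3\big)+2\beta\sum_{i<j}r_ir_j(1-\lambda r_i-\lambda r_j).\tag{4}$$

The derivative of (4) in any $r_i$ is at most $c_0G_\lambda$, where $c_0=8+2\beta$. Put

$$D_\lambda(y,y')=\sum_i\big(r_\lambda(y'_i)-r_\lambda(y_i)\big)^+.$$

Lemma 4 gives

$$dD_\lambda(Y,Y')\le dM+c_0\,G_\lambda(Y')\,D_\lambda(Y,Y')\,dt.\tag{5}$$

Thus $\exp(-c_0\int_0^t G_\lambda(Y'))\,D_\lambda(Y,Y')$ is a nonnegative local supermartingale. If it starts at $0$, it stays there. This proves order preservation and pathwise uniqueness.

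Adding (5) to the same inequality with $Y$ and $Y'$ exchanged shows that

$$\exp\Big(-c_0\int_0^t\big[G_\lambda(Y)+G_\lambda(Y')\big]\Big)\,d_\lambda\big(Y(t),Y'(t)\big)\quad\text{is a local supermartingale.}\tag{6}$$

Take one solution empty and stop when $G_\lambda$ reaches a level $b$. This gives

$$\mathbb P\Big(\sup_{t\le T}G_\lambda(Y(t))\ge b\,\Big|\,\mathcal F_0\Big)\le e^{c_0bT}\,G_\lambda(Y(0))/b.\tag{7}$$

Combining (3), (6), and (7) with $b=1$, we obtain

$$\mathbb P\Big(\sup_{t\le T}d(Y,Y')>\varepsilon\,\Big|\,\mathcal F_0\Big)\le e^{2c_0T}\Big[G_\lambda(Y(0))+G_\lambda(Y'(0))+\frac{\lambda^2}\varepsilon d\big(Y(0),Y'(0)\big)\Big].\tag{8}$$

As $\lambda\to\infty$, $G_\lambda\to0$ uniformly on compact subsets of $\mathbb X$. So (8) proves the continuity statement in Theorem 2.

## 3. Existence

Finite systems with weak repulsion are treated in [M, LMS]. We include a short construction, which also identifies the one-time law.

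**Step 1: almost every finite configuration.** Put

$$u_\varepsilon(x)=\log\frac{x+\sqrt{x^2+4\varepsilon^2}}2,\qquad U_\varepsilon(x)=\beta\sum_{i<j\le N}u_\varepsilon(x_j-x_i).$$

On $[0,\infty)^N$ consider

$$dX_i=2\sqrt{X_i}\,dB_i+\big(\delta-X_i+2X_i\,\partial_iU_\varepsilon(X)\big)dt.$$

Here $U_\varepsilon$ is smooth with bounded gradient. So this is a non-explosive Girsanov transform of independent Cox–Ingersoll–Ross processes, and it is reversible for the density proportional to $e^{U_\varepsilon}\prod_i x_i^{\delta/2-1}e^{-x_i/2}$. Run it in stationarity.

As $\varepsilon\to0$ we have $e^{u_\varepsilon(x)}\to x^+$. The stationary densities therefore converge to the density proportional to $\Delta^\beta\prod_i x_i^{\delta/2-1}e^{-x_i/2}$ on the ordered chamber. With $p=1+\beta/2$ and $\varepsilon\le1$,

$$e^{\beta u_\varepsilon(x)}\,u_\varepsilon'(x)^p\le(x^2+4\varepsilon^2)^{(\beta-p)/2}\le|x|^{\beta/2-1}+(2+|x|)^\beta.$$

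Hence each drift term is bounded in $L^p$, uniformly in $\varepsilon$. This gives tightness of the processes and uniform integrability of the drifts. The drifts converge locally uniformly on the open chamber. So any limit point $X$ is a stationary weak solution of (1) with the extra drift $-X_i$.

For $t_0>0$, the process $Y(t)=tX(\log(t/t_0))$, $t\ge t_0$, is then a weak solution of (1). Its density at time $t$ is proportional to

$$\Delta(y)^\beta\prod_i y_i^{\delta/2-1}e^{-y_i/(2t)}.\tag{9}$$

Condition on $Y(t_0)$ and apply the Yamada–Watanabe theorem. This gives strong solutions from Lebesgue-almost every $N$-point configuration, for every $N$.

**Step 2: every configuration.** Given $y\in\mathbb X$, choose configurations $y^m\to y$ as in Step 1, with no more particles than $y$. For random $y$, choose them measurably from a countable set and condition on $y$. By (8), a subsequence of the solutions $Y^m$ converges almost surely in $C([0,\infty),\mathbb X)$ to some process $Y$. We show that $Y$ is a solution.

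Let $y_n<\infty$. For large $m$, the sum $\Sigma_n^m=\sum_{i\le n}Y_i^m$ satisfies

$$d\Sigma^m_n=\sum_{i\le n}2\sqrt{Y_i^m}\,dB_i+c_n\,dt-J_n(Y^m)\,dt,$$

where

$$c_n=n\delta+\beta n(n-1),\qquad J_n(y)=2\beta\sum_{i\le n<j}\frac{y_i}{y_j-y_i}\ge0 .$$

The process $\Sigma^m_n(t)+c_n(T-t)$ is a nonnegative supermartingale on $[0,T]$. Its supremum is therefore tight, and $Y_n$ stays finite.

The stochastic integrals converge. So, along a further subsequence, $\int_0^tJ_n(Y^m)$ converges locally uniformly to a continuous nondecreasing process $A_n$. Since $J_n$ is $d$-continuous on $\{y_n<y_{n+1}\}$,

$$dA_n=\mathbf 1\{Y_n<Y_{n+1}\}J_n(Y)\,dt+dR_n,$$

where the measure $dR_n$ is carried by $\{Y_n=Y_{n+1}\}$. Put $R_0=0$. It remains to show that collision times have measure zero and that every $R_n$ vanishes.

We use the following consequence of Tanaka's formula and the occupation formula. If $Z\ge0$ is a continuous semimartingale, then

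$$\int_0^t\mathbf 1\{Z>0\}\frac{d\langle Z\rangle}Z<\infty\ \text{ for all }t\quad\Longrightarrow\quad\mathbf 1\{Z=0\}\,dZ=0.\tag{10}$$

Apply (10) to $\Sigma_n=\sum_{i\le n}Y_i$, for which $d\langle\Sigma_n\rangle=4\Sigma_n\,dt$. On $\{Y_n=0<Y_{n+1}\}$ we get $c_n\,dt=dA_n=0$. Taking the union over $n$ shows that $\{t:Y_1(t)=0\}$ is null. On $\{Y_n=Y_{n+1}>0\}$ we have $J_n(Y^m)\to\infty$, so this set is null by Fatou's lemma.

Next let $Z=Y_{n+1}-Y_n$, where $y_{n+1}<\infty$. Then $d\langle Z\rangle/Z=(4+8Y_n/Z)\,dt$, which is locally integrable because $J_n(Y)$ is. So (10) gives

$$2\,dR_n=dR_{n-1}+dR_{n+1}\qquad\text{on }\{Y_n=Y_{n+1}\}.$$

Let $E$ be the set of times $t\le T$ at which $Y_p=\dots=Y_q$ is a maximal cluster. The sequence $n\mapsto\int_EdR_n$ is affine on $p-1\le n\le q$ and vanishes at both ends. Hence it is zero, and so $R_n=0$ for all $n$.

Subtracting the equations for $\Sigma_i$ and $\Sigma_{i-1}$ gives (1). This proves Theorem 2. ∎

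Letting $t_0\to0$ in Step 1 and using continuity shows that $Y^N(t)$ has density (9). This gives the one-time law of $L^N$ stated in Section 1.

## 4. Estimates at a fixed time

Let

$$\rho_N(dy)=\frac1\pi\sqrt{\frac1y-\frac1{4N^2}}\;dy\quad\text{on }[0,4N^2],\qquad F_N(y)=\rho_N[0,y].$$

This is a Marchenko–Pastur measure of mass $N$. For $\operatorname{Im}w>0$,

$$H_0(w):=\frac1{2N}+\int\frac{\rho_N(dy)}{y-w}=\frac1{2N}\sqrt{\frac{w-4N^2}w}.\tag{11}$$

The boundary values of $\operatorname{Re}H_0$ vanish on $(0,4N^2)$. Write $\mathcal N(y)=\#\{i:\xi_i^N\le y\}$.

**Lemma 5.** We have $\sup_N\mathbb E\,G(\xi^N)<\infty$. For $N\ge2$, with probability at least $1-N^{-10}$,

$$\sup_y|\mathcal N(y)-F_N(y)|\le C(\log N)^{3/2}.$$

*Proof.* Let $w=E+\mathrm i\eta$ with $0\le E\le4N^2$ and $0<\eta\le4N^2$. Write $y=\xi^N$ and put

$$g(w)=\sum_i\frac1{y_i-w},\qquad H_\pm=g+\frac1{2N}\pm H_0.$$

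Then $H_+H_-=g^2+g/N+1/w$. Integrate by parts in (2) with the vector field $(y_i/(y_i-w))_i$. There are no boundary terms, because $\beta,\delta>0$. For smooth bounded $\Phi$ with bounded gradient we get

$$\frac\beta2\mathbb E[H_+H_-\Phi]=\mathbb E\Big[\Big(\frac{\beta-2}2g'+\frac{\delta-2}2\frac gw\Big)\Phi\Big]+\mathbb E\sum_i\frac{y_i\,\partial_i\Phi}{w(y_i-w)}.\tag{12}$$

The argument of $H_0$ is half the angle subtended at $w$ by $[0,4N^2]$, so it lies in $[\pi/8,\pi/2]$. Since $\operatorname{Im}g>0$, it follows that $|H_0|+|H_-|\le C|H_+|$. By (11), also $1/(2N)\le|H_0||w|/\eta$. Therefore

$$|g'|\le\sum_i\frac1{|y_i-w|^2}=\frac{\operatorname{Im}g}\eta\le\frac{|H_+|}\eta,\qquad\Big|\frac gw\Big|\le\frac{C|H_+|}\eta,\qquad\Big|\frac{y_i}{w(y_i-w)}\Big|\le\frac2\eta .$$

For an integer $q\ge1$ take $\Phi=|H_-|^{2q-2}\,\overline{H_-}/H_+$. It satisfies

$$|\partial_i\Phi|\le \frac{Cq\,|H_-|^{2q-2}}{|H_+|\,|y_i-w|^2}.$$

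So (12) gives

$$\mathbb E|H_-|^{2q}\le C\eta^{-1}\mathbb E|H_-|^{2q-1}+Cq\eta^{-2}\mathbb E|H_-|^{2q-2},$$

and Hölder's inequality yields

$$\|H_-(w)\|_{2q}\le C\sqrt q/\eta.\tag{13}$$

Since $G(y)\le\sum_i(1+y_i)/(1+y_i^2)\le2|g(\mathrm i)|$, the first claim follows.

For the second claim, put

$$\Theta(w)=-\frac1\pi\int\arg(x-w)\,d(\mathcal N-F_N)(x).$$

Then $\Theta(w)-\Theta(\mathrm i)=\pi^{-1}\operatorname{Im}\int_{\mathrm i}^wH_-$. Also $|\Theta(\mathrm i)|\le C(1+|H_-(\mathrm i)|)$, because $\arctan(1/x)\le C(1+x)/(1+x^2)$. Integrate (13) along the path

$$\mathrm i\ \to\ 4N^2\mathrm i\ \to\ E+4N^2\mathrm i\ \to\ E+\mathrm i/N.$$

This gives $\|\Theta(E+\mathrm i/N)\|_{2q}\le C\sqrt q\log N$. Take $q=\lceil10\log N\rceil$. By Markov's inequality, with probability at least $1-N^{-10}$ we have $|\Theta(E+\mathrm i/N)|\le C(\log N)^{3/2}$ for all integers $E\in[0,4N^2]$.

Finally,

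$$\mathcal N(E-1)-F_N(E+1)-2\le\Theta(E+\mathrm i/N)\le\mathcal N(E+1)-F_N(E-1)+2.$$

The increments of $F_N$ over unit intervals are bounded, and both $\mathcal N$ and $F_N$ are monotone with values in $[0,N]$. The claim follows. ∎

We next use the Holley–Preston theorem [P]. If probability densities $p,p'$ on $\mathbb R^n$ satisfy

$$p(z\wedge z')\,p'(z\vee z')\ge p(z)\,p'(z')\quad\text{for all }z,z',\tag{14}$$

then there is a coupling of $Z\sim p$ and $Z'\sim p'$ with $Z\le Z'$. When such a coupling exists we write $Z\preceq Z'$.

**Proposition 6.** For $N\ge2$ there is a coupling with $\mathbb E\,d(\xi^N,\xi)\le C(\log N)^{3/2}/N$. Moreover, $\mathbb E\,G(\xi)<\infty$, and $\xi_k/k^2\to\pi^2/4$ almost surely.

*Proof.* We first compare $\xi^N$ with $\xi^{N'}$, for large $N$ and $N\le N'\le2N$.

**Step 1: coordinates.** By Lemma 5 there is an integer $\ell\asymp(\log N)^{3/2}$ such that, for $m\in\{N,N'\}$, the event

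$$\mathcal R_m=\{|F_m(\xi^m_i)-i|\le\ell\text{ for all }i\le m\}$$

has probability at least $1-N^{-10}$. We condition $\xi^m$ on $\mathcal R_m$. Since $d\le2N$ on the configurations involved, this costs $O(N^{-9})$ in expected distance.

Put

$$n=\lfloor N/4\rfloor,\qquad b_-=n-\ell,\qquad b_+=n+\ell+1,\qquad Z_i^m=F_m(\xi_i^m)^2,\qquad Z^m=(Z_i^m)_{i\le n}.$$

Let $\gamma:[0,m]\to[0,4m^2]$ be the inverse of $F_m$, and let $S(z)=\gamma(\sqrt z)$. Then $S(z)=m^2S_*(z/m^2)$ for a fixed function $S_*$. This function is smooth on $[0,1/4]$, with $S_*'>0$, $S_*(0)=0$ and $S_*'(0)=\pi^2/4$.

Condition also on $(\xi_j^m)_{j>n}$. The density of $Z^m$ is then proportional to $\Delta(z)^\beta e^{U_m(z)}\prod_i z_i^{\delta/2-1}$ on the convex set

$$\Omega_m=\{0<z_1<\dots<z_n<Z^m_{n+1},\ \ |\sqrt{z_i}-i|\le\ell\text{ for all }i\}.$$

Here, with $\Gamma(z,x)=\log\frac{S(z)-S(x)}{z-x}$,

$$U_m=\beta\sum_{i<j\le n}\Gamma(z_i,z_j)+\sum_{i\le n}\Big[\log S'(z_i)+\frac{\delta-2}2\log\frac{S(z_i)}{z_i}-\frac{\beta S(z_i)}{2m}+\beta\sum_{j>n}\log\big(\xi_j^m-S(z_i)\big)\Big].$$

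**Step 2: the force is nearly independent of $m$.** For $0<z<b^2$ put

$$f_b(z)=\int_b^\infty\frac{dx}{x^2-z}=\mathrm{p.v.}\int_0^b\frac{dx}{z-x^2}.$$

The function $x\mapsto\partial_1\Gamma(z,x^2)$ is $O(N^{-2})$, with derivative $O(N^{-3})$. So, for $b=b_\pm$ and on $\Omega_m$,

$$\sum_{j\le n,\,j\ne i}\partial_1\Gamma(z_i,z_j)=\int_0^b\partial_1\Gamma(z_i,x^2)\,dx+O(\ell/N^2).$$

The vanishing of $\operatorname{Re}H_0$ in (11) gives, for $0<z<b^2$,

$$\int_0^b\partial_1\Gamma(z,x^2)\,dx=S'(z)\Big[\frac1{2m}+\int_b^m\frac{dx}{\gamma(x)-S(z)}\Big]-f_b(z).$$

Consequently, if $z_i<b^2$,

$$\partial_iU_m=-\beta f_b(z_i)+\beta S'(z_i)\Big[\int_b^m\frac{dx}{\gamma(x)-S(z_i)}-\sum_{j>n}\frac1{\xi^m_j-S(z_i)}\Big]+O(\ell/N^2).$$

On $\mathcal R_m$, comparison of the sum with the integral shows that the bracket is nonnegative for $b=b_-$ and nonpositive for $b=b_+$. Thus, on $\Omega_m$,

$$\begin{aligned}\partial_iU_m&\le-\beta f_{b_+}(z_i)+C\ell/N^2,\\ \partial_iU_m&\ge-\beta f_{b_-}(z_i)-C\ell/N^2\qquad\text{if }z_i<b_-^2.\end{aligned}\tag{15}$$

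**Step 3: stochastic domination.** Let $\theta=1+C_1\ell/N$ with $C_1$ large. Then $\sqrt\theta\,b_-\ge b_+$. For $z<b_+^2$, using $f_{b_+}\ge1/b_+$,

$$\theta^{-1}f_{b_-}(z/\theta)=\theta^{-1/2}f_{\sqrt\theta b_-}(z)\le f_{b_+}(z)-\frac{1-\theta^{-1/2}}{b_+}.$$

For $C_1$ large, the last term dominates the errors in (15). Put $U=U_N$ and $\tilde U=U_{N'}(\cdot/\theta)$. We have shown that

$$\partial_iU(z)\le\partial_i\tilde U(z')\qquad\text{whenever }z\in\Omega_N,\ z'\in\theta\Omega_{N'},\ z_i=z_i'.\tag{16}$$

We check (14) for the conditional densities of $Z^N$ and $\theta Z^{N'}$. Let $z\in\Omega_N$ and $z'\in\theta\Omega_{N'}$.

* Since $Z^N_{n+1}\le b_+^2\le\theta Z^{N'}_{n+1}$, we have $z\wedge z'\in\Omega_N$ and $z\vee z'\in\theta\Omega_{N'}$.
* Since $\log(x_2-x_1)$ has a positive mixed derivative, $\Delta(z\wedge z')\Delta(z\vee z')\ge\Delta(z)\Delta(z')$.
* The segments from $z\wedge z'$ to $z$ and from $z'$ to $z\vee z'$ move the same coordinates through the same values. So (16) gives $U(z)-U(z\wedge z')\le\tilde U(z\vee z')-\tilde U(z')$.

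The factors $z_i^{\delta/2-1}$ cancel, so (14) holds. Averaging over the outer particles gives $Z^N\preceq\theta Z^{N'}$. The bounds (15) are the same for both sizes, so also $Z^{N'}\preceq\theta Z^N$.

**Step 4: conclusion.** Regard $\hat Z^m=\frac{\pi^2}4Z^m$ as an element of $\mathbb X$. For $i\le n$ we have $\hat Z_i^m\asymp\xi_i^m$ and $|\hat Z^m_i-\xi_i^m|\le C(\xi_i^m)^2/N^2$. For $i>n$ we have $\xi_i^m\ge cN^2$. Hence $d(\hat Z^m,\xi^m)\le C/N$, and so $\mathbb E\,G(\hat Z^m)\le C$.

Choose a coupling with $\hat Z^N\le\theta\hat Z^{N'}$. Using $\theta\hat Z^{N'}\preceq\theta^2\hat Z^N$ and (3),

$$\mathbb E\,d(\hat Z^N,\theta\hat Z^{N'})=\mathbb E\,G(\hat Z^N)-\mathbb E\,G(\theta\hat Z^{N'})\le\mathbb E\,G(\hat Z^N)-\mathbb E\,G(\theta^2\hat Z^N)\le C\ell/N.$$

By (3) again, the $1$-Wasserstein distance between $\xi^N$ and $\xi^{N'}$ is at most $C\ell/N$. Summing over dyadic scales shows that $(\xi^N)$ is Cauchy for this complete metric, with the stated rate. The limit is $\xi$ by [RR]. Since $G$ is $1$-Lipschitz, $\mathbb E\,G(\xi)<\infty$.

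Finally take $N=k^5$. Outside an event of probability $O(k^{-2}(\log k)^{3/2})$ we have both $|F_N(\xi_k^N)-k|\le\ell$ and $|r(\xi_k^N)-r(\xi_k)|\le k^{-3}$. These force $\xi_k=(1+o(1))\pi^2k^2/4$, with a deterministic bound on the $o(1)$. The Borel–Cantelli lemma finishes the proof. ∎

## 5. Proof of Theorem 1(i)

By Proposition 6, $L^N(0)$ and $L^N(t)$ both converge in law to $\xi$ in $\mathbb X$. By Theorem 2 the law of $\xi$ is therefore invariant. Let $\mathcal B$ be the corresponding two-sided stationary solution.

**Upper bound.** Let $\ell=C(\log N)^{3/2}$ be the bound in Lemma 5. By Proposition 6 and (3), for each $|t|\le T$ the $1$-Wasserstein distance between $L^N(t)$ and $\mathcal B(t)$ is at most $C\ell/N$. Use such a coupling at time $-T$, and then drive both processes by the same Brownian motions.

On the event in Lemma 5, the bound $F_N(y)\le2\sqrt y/\pi$ gives

$$G_\ell(\xi^N)=\int_0^\infty\frac{\mathcal N(y)\,dy}{(\ell+y)^2}\le\ell^{-1/2}+1\le2.$$

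Also $G_\ell(\xi^N)\le N$ always, and $G_\ell$ is $1$-Lipschitz for $d$. Hence $\mathbb E(G_\ell-2)^+\le C\ell/N$ for both $L^N(t)$ and $\mathcal B(t)$. So, outside an event of probability $C\ell/N$,

$$\int_{-T}^T\big[G_\ell(L^N)+G_\ell(\mathcal B)\big]dt\le8T+1.$$

Apply the maximal inequality to (6) with $\lambda=\ell$, and use $d\le\ell^2d_\ell$. For $0<x\le1$ we get

$$\mathbb P\Big(\sup_{|t|\le T}d(L^N,\mathcal B)>x\Big)\le1\wedge\frac{C\ell^3}{Nx}.$$

Integrating over $x$ gives $C\ell^3(\log N)/N$, which is the stated bound.

**Lower bound.** Since $\mathcal B$ is stationary, twice the cost of any coupling is at least

$$\mathbb E\,r(L_1^N(0))-\mathbb E\,r(L_1^N(T))=\mathbb E\Big[r(\xi^N_1)-r\big((1+\tfrac{\beta T}N)\xi_1^N\big)\Big]\sim\frac{\beta T}N\,\mathbb E\frac{\xi_1}{(1+\xi_1)^2}.$$

The last expectation is positive. ∎

## 6. Proof of Theorem 1(ii)

For a finite configuration put $P(y)=\sum_{i<j}(y_i+y_j)/(y_i-y_j)^2$. The three-body terms cancel in the identity

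$$\sum_iy_i\Big(\sum_{j\ne i}\frac1{y_i-y_j}\Big)^2=P(y).$$

Two facts follow.

* Under the finite system (1), $\log\Delta$ has drift $2(\beta-1)P$ until the first collision.
* The generator $\mathcal A=\sum_i(2y_i\partial_i^2+\delta\partial_i)$ of independent squared Bessel processes satisfies $\mathcal A\Delta^{\beta/2}=\frac{\beta(\beta-2)}2P\,\Delta^{\beta/2}$.

**No collisions.** Let $Y$ be $\mathcal B$, or $L^N$ on $(-N/\beta,\infty)$. Its particles are distinct at all rational times. Fix $n$, $m$ and a rational $t_0$. Let $\tau$ be the first time after $t_0$ at which $Y_{n+1}-Y_n\le1/m$ or $Y_n+G(Y)\ge m$, capped at $t_0+m$.

On $[t_0,\tau]$, the drift exerted on $Y_i$, $i\le n$, by the particles $j>n$ is $2\sqrt{Y_i}$ times a bounded process. Girsanov's theorem removes it. Under the new, equivalent measure, $\log\Delta(Y_1,\dots,Y_n)$ is a local martingale plus a nondecreasing process. It therefore cannot tend to $-\infty$ (McKean's argument).

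Any collision would occur among the first $n$ particles inside one of these countably many intervals. Hence there are none.

**Finite $N$.** Apply Girsanov's theorem up to exit times from compact sets of strictly ordered configurations, and then use the absence of collisions. Given $L^N(-T)$, the law of $L^N$ on $[-T,T]$ has density

$$\mathbf 1\{\text{no collision}\}\,\frac{\Delta(y(T))^{\beta/2}}{\Delta(y(-T))^{\beta/2}}\,\exp\Big(-\frac{\beta(\beta-2)}2\int_{-T}^TP(y(t))\,dt\Big)$$

with respect to independent squared Bessel processes. Taking $[u,v]\subset(-T,T)$, we see that $L^N|_{[-T,T]}$ has the stated Gibbs property.

**The limit.** Given a path $\omega$ on $[-T,T]$, obtain $\omega'$ by replacing its restriction to $I\times[u,v]$ with independent free bridges having the same endpoints. For $\omega=L^N$, the Gibbs property gives

$$\mathbb E\big[F(\omega,\omega')W(\omega')\big]=\mathbb E\big[F(\omega',\omega)W(\omega')\big]\qquad(F\ge0).\tag{17}$$

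Squared Bessel bridges are weakly continuous in their endpoints [RY, Ch. XI, §3]. By part (i), the pair $(\omega,\omega')$ therefore converges in law to the corresponding pair for $\mathcal B$.

Let $O_m$ be the open set of paths for which, throughout $[u,v]$, the curves in $I$ are below $m$, all gaps adjacent to them exceed $1/m$, and $G<m$. On $O_m$ the weight $W$ is bounded and continuous for the uniform $d$-metric. Indeed, for $i\in I$ the summand $(y_i+y_j)/(y_i-y_j)^2$ is a uniformly Lipschitz function of $r(y_j)$ that vanishes at $r(y_j)=0$.

So (17) passes to $\omega=\mathcal B$ for bounded continuous $F$ supported in $O_m\times O_m$. It then holds for every measurable $F\ge0$ that vanishes outside $O\times O$, where $O=\bigcup_mO_m$.

Condition on the exterior data, which $\omega$ and $\omega'$ share. Let $\nu$ be the conditional law of $\mathcal B$. It is carried by $O$. Let $\mu$ be the free bridge law multiplied by $W$. Then (17) says that, almost surely,

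$$\nu\otimes\mu=\mu\otimes\nu.$$

Choose $m$ with $\nu(O_m)>0$. Then $\nu(O_m)\,\mu=\mu(O_m)\,\nu$, and $\mu(O_m)<\infty$.

Also $\mu\ne0$. Indeed, the endpoints are positive, and the exterior data admit a strictly positive, strictly ordered filling. A squared Bessel bridge charges every neighbourhood of a positive continuous path with the same endpoints.

Hence $\mu$ has finite positive mass and $\nu$ is its normalisation. This holds for every large $T$, which proves the claim. ∎

## 7. Proof of Theorem 3(i)

**Lemma 7.** Let $Y,Y'$ be solutions with infinitely many particles, driven by the same Brownian motions. If $Y_k(0)\le Y'_k(0)$ for all but finitely many $k$, then $\int_0^\infty D_1(Y,Y')\,dt<\infty$ almost surely.

*Proof.* Fix $0<p<\min(1,\delta/2)$ and take $\varphi'=r^p$. The function $v(y)=(1+y)^{1-p}-(1+y)^{-p}$ is concave, so $V$ decreases in each variable. Also $s=(\delta-2p)r^p+2p\,r^{p+1}$, whose derivative in $r$ is at least $c=p(\delta-2p)>0$. For configurations of equal finite size it follows that

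$$\Psi(y\vee y')-\Psi(y')\le-c\,D_1(y,y').$$

Apply Lemma 4(a) to the solutions started from the first $m$ coordinates. Let $m\to\infty$, using Theorem 2 and Fatou's lemma. We obtain

$$c\,\mathbb E\Big[\int_0^\infty D_1(Y,Y')\,dt\,\Big|\,\mathcal F_0\Big]\le\sum_k\big(\varphi(Y_k(0))-\varphi(Y'_k(0))\big)^+<\infty.\qquad∎$$

To prove Theorem 3(i), we may assume $\sigma=1$ by scaling. Fix $\theta\in(1,2)$. Let $Y^-,Y^0,Y^+$ start from $\xi/\theta$, $\xi$, $\theta\xi$, and drive them by the same Brownian motions as $Y$. They are stationary and ordered, so

$$\mathbb E\,d\big(Y^-(t),Y^+(t)\big)=\mathbb E\,G(\xi/\theta)-\mathbb E\,G(\theta\xi)\le C(\theta-1).$$

Moreover,

$$d(Y,Y^0)\le D_1(Y,Y^+)+D_1(Y^-,Y)+d(Y^-,Y^+).$$

By Proposition 6, $\xi_k/\theta\le y_k\le\theta\xi_k$ for all large $k$. By Lemma 7, the first two terms on the right are almost surely integrable over $[0,\infty)$. Since $\theta$ is arbitrary,

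$$\int_{t-1}^t\mathbb E\big[1\wedge d(Y(s),Y^0(s))\big]\,ds\to0\qquad(t\to\infty).$$

Choose deterministic times $s_t\in[t-1,t]$ at which the integrand tends to $0$. Apply (8) from time $s_t$, noting that $G_\lambda(Y^0(s_t))$ has the law of $G_\lambda(\xi)$. Letting $t\to\infty$ and then $\lambda\to\infty$ shows that $\sup_{[t,t+T]}d(Y,Y^0)\to0$ in probability. ∎

## 8. Proof of Theorem 3(ii)

The mixtures are clearly stationary. Conversely, let $Y$ be any stationary solution. The main task is to show that $Y(0)$ has an asymptotic density. Put

$$U_\lambda=\sqrt\lambda\,G_\lambda,\qquad Q_\lambda=\beta U_\lambda^2+(\delta-2)G_\lambda+(2-\beta)\lambda\sum_ir_\lambda(y_i)^2.$$

For every $\varepsilon>0$,

$$|Q_\lambda-\beta U_\lambda^2|+2G_\lambda\le CG_\lambda\le\varepsilon U_\lambda^2+C_\varepsilon/\lambda.\tag{18}$$

Expression (4) equals $\partial_\lambda Q_\lambda$. So the equality case of Lemma 4 reads

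$$dG_\lambda=\partial_\lambda Q_\lambda\,dt-\sum_i2\sqrt{Y_i}\,r_\lambda(Y_i)^2\,dB_i.\tag{19}$$

**Step 1: a height function and its speed.** Let $M_t(\lambda)=\sum_i\int_0^t2\sqrt{Y_i}\,r_\lambda(Y_i)\,dB_i$. Then $d\langle M(\lambda)\rangle\le4G_\lambda\,dt$. Define

$$h_t(\lambda)=\int_1^\lambda G_\mu(Y(t))\,d\mu+\int_0^tQ_1(Y(s))\,ds+M_t(1).$$

By (19) and the stochastic Fubini theorem,

$$dh_t(\lambda)=Q_\lambda\,dt+dM_t(\lambda),\qquad\partial_\lambda h_t(\lambda)=G_\lambda.\tag{20}$$

By (18), $Q_\lambda\ge-C/\lambda$ and $G_\lambda\le Q_\lambda+C$. The strong law for local martingales therefore gives $M_t(\lambda)=o\big(\int_0^t(Q_\lambda+C+1)\,ds\big)$. By Birkhoff's theorem, $h_t(\lambda)/t$ converges almost surely to a limit in $[-C/\lambda,\infty]$.

The process $h_t(\lambda)-h_t(1)$ is stationary, so divided by $t$ it tends to $0$ in probability. Hence the limit does not depend on $\lambda$. That is, there is a random $\kappa\in[0,\infty]$ such that, for each $\lambda$,

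$$h_t(\lambda)/t\to\kappa\quad\text{almost surely}.\tag{21}$$

**Step 2: a Hopf–Lax argument.** We show that

$$h_0(x^2)/x\to2\sqrt{\kappa/\beta}\quad\text{almost surely as }x\to\infty.\tag{22}$$

Fix a rational $\varepsilon\in(0,\beta)$ and an integer $x_*\ge1$. Let $x_s\ge x_*$ be an adapted $C^1$ curve, defined up to a stopping time $\tau$, and write $u_s=U_{x_s^2}(Y(s))$. By (20) and the Itô–Wentzell formula,

$$d\big[h_s(x_s^2)\big]=(Q_{x_s^2}+2\dot x_su_s)\,ds+d\tilde M_s,\qquad d\langle\tilde M\rangle_s\le4G_{x_s^2}\,ds.$$

The exponential supermartingale inequality gives $|\tilde M_s|\le\frac12\langle\tilde M\rangle_s+\zeta$ for all $s$, where $\mathbb P(\zeta>z)\le2e^{-z}$. With (18) we get, on $\{\tau<\infty\}$,

$$\Big|h_\tau(x_\tau^2)-h_0(x_0^2)-\int_0^\tau(\beta u_s^2+2\dot x_su_s)\,ds\Big|\le\varepsilon\int_0^\tau u_s^2\,ds+\frac{C_\varepsilon\tau}{x_*^2}+\zeta.\tag{23}$$

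We use families of curves indexed by an integer starting point $x_0=x$. For each family, $\zeta=o(x)$ almost surely by the Borel–Cantelli lemma.

*Upper bound.* Move linearly from $x$ to $x_*$ in time $cx$, with $c>0$ rational. Since $(\beta-\varepsilon)u^2+2\dot xu\ge-\dot x^2/(\beta-\varepsilon)$, inequality (23) gives

$$h_0(x^2)\le h_{cx}(x_*^2)+\frac x{(\beta-\varepsilon)c}+\frac{C_\varepsilon cx}{x_*^2}+\zeta.\tag{24}$$

Divide by $x$ and use (21). Then let $x_*\to\infty$, let $\varepsilon\to0$, and optimise over $c$. This gives $\limsup h_0(x^2)/x\le2\sqrt{\kappa/\beta}$.

*Lower bound.* Since $h_0\ge0$, we may work on the event $\{\kappa>0\}$. There $Y$ is nonempty, so $\int_0^\infty G(Y)\,ds=\infty$ by Poincaré recurrence.

Solve $\dot x_s=-(\beta+\varepsilon)u_s$ from $x_0=x$, until the time $\tau$ at which $x_s=x_*$. Since $\lambda G_\lambda\ge G$, we have $\frac d{ds}x_s^2\le-2\beta G(Y(s))$, so $\tau<\infty$. Along this curve,

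$$(\beta+\varepsilon)u^2+2\dot xu=-\dot x^2/(\beta+\varepsilon).$$

By (23) and the Cauchy–Schwarz inequality,

$$h_0(x^2)\ge h_\tau(x_*^2)-\frac{C_\varepsilon\tau}{x_*^2}+\frac{(x-x_*)^2}{(\beta+\varepsilon)\tau}-\zeta.$$

Let $0<\kappa'<\kappa$ and take $x_*$ large. By (21), the first two terms together are at least $\kappa'\tau-C(\omega)$, whatever the value of $\tau$. Minimising over $\tau$ gives

$$\liminf_{x\to\infty} h_0(x^2)/x\ge2\sqrt{\kappa'/(\beta+\varepsilon)}.$$

This proves (22) along the integers. Since $h_0$ is monotone, (22) holds in general.

**Step 3: $\kappa$ is finite.** We first show that the variables $U_\lambda(Y(0))$, $\lambda\ge1$, are tight. By (19), $U_\lambda$ has drift

$$2\beta\sqrt\lambda\,U_\lambda\,\partial_\lambda U_\lambda+O(U_\lambda/\lambda).$$

Also $d\langle U_\lambda\rangle\le4\lambda^{-1}U_\lambda\,dt$ and $|\partial_\lambda U_\lambda|\le CU_\lambda/\lambda$.

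For $R\ge1$, let $\psi$ increase smoothly from $0$ on $[0,R]$ to $1$ on $[2R,\infty)$, with $|\psi'|\le C/R$ and $|\psi''|\le C/R^2$. Let $f'(u)=\psi'(u)/(2\beta u)$. The process $f(U_\lambda)$ is bounded and stationary. Its drift is bounded and equals

$$\sqrt\lambda\,\partial_\lambda\big[\psi(U_\lambda)\big]+O\big(1/(R\lambda)\big).$$

This drift has mean zero, so $|\partial_\lambda\mathbb E\,\psi(U_\lambda)|\le CR^{-1}\lambda^{-3/2}$. Integrating in $\lambda$ gives

$$\mathbb P(U_\lambda\ge2R)\le\mathbb P(U_1\ge R)+C/R,$$

which is the claimed tightness.

Now let $t=cx$ with $0<c<1$. By (7) with $b=1/t$,

$$\mathbb P\Big(\sup_{s\le t}U_{x^2}(Y(s))\ge1/c\,\Big|\,\mathcal F_0\Big)\le e^{c_0}c\,U_{x^2}(Y(0)).$$

For small $c$, this event therefore has small probability, uniformly in $x$. On its complement, add (23) for the constant curve $x_s=x$ to (24) with $x_*=1$. We get

$$0\le h_t(x^2)-h_t(1)\le Cx/c+\zeta+\zeta',$$

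where $\zeta$ and $\zeta'$ have exponential tails as above. By stationarity, $h_t(x^2)-h_t(1)$ has the law of $h_0(x^2)$. So $h_0(x^2)/x$ is tight, and (22) forces $\kappa<\infty$ almost surely.

**Step 4: conclusion.** Put $A=\sqrt{\kappa/\beta}$. Since $h_0'(\lambda)=G_\lambda(Y(0))$ is monotone, (22) implies $\sqrt\lambda\,G_\lambda(Y(0))\to A$. Karamata's Tauberian theorem for Stieltjes transforms [BGT, Theorem 1.7.4] turns this into

$$\#\{k:Y_k(0)\le y\}\big/\sqrt y\to2A/\pi.$$

For $A=0$ this follows directly, because the count is at most $2yG_y(Y(0))$. Thus, almost surely,

$$Y_k(0)/k^2\to\sigma\pi^2/4,\qquad\sigma=A^{-2}\in(0,\infty].$$

Condition on $Y(0)=y$. If $\sigma<\infty$, part (i) gives $Y(t)\Rightarrow\sigma\xi$.

If $\sigma=\infty$, take any finite $\sigma'$ and let $Y'$ start from $(y_k\wedge\sigma'\pi^2k^2/4)_k$. By order preservation and part (i),

$$G(Y(t))\le G(Y'(t))\Rightarrow G(\sigma'\xi).$$

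Letting $\sigma'\to\infty$ shows that $Y(t)$ tends to the empty configuration.

The law of $Y(t)$ does not depend on $t$. It is therefore the corresponding mixture of the laws of $\sigma\xi$. By Theorem 2, $Y$ is the same mixture of the processes $\sigma\mathcal B(\cdot/\sigma)$. ∎
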